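\documentclass[12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\setlist[enumerate,1]{label=\textnormal{(\roman*)}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\dH}{\dim_{\mathrm H}}

\title{A Sharp Transition in the Dimension Spectrum of Singular Matrices with at Least as Many Forms as Variables}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We compute the Hausdorff dimension of the set of real $m\times n$ matrices with uniform Diophantine exponent $\omega$, for all $m\ge n\ge30$ and all $\omega>n/m$. This solves a problem of Bugeaud, Cheung and Chevallier in that range. The answer changes character at $m=1+n^2/4$. Up to this value the dimension is a continuous decreasing function of $\omega$. Beyond it the dimension jumps at exactly two exponents, which gives a negative answer to a question of Das, Fishman, Simmons and Urba\'nski. An example shows that the formula can fail for $n\le6$. The proof reduces each lattice trajectory to a sequence of records and applies a deterministic inequality to that sequence, following an idea of Samanta for killed branching random walks.
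\end{abstract}

\section{Introduction}

Let $A$ be a real $m\times n$ matrix, viewed as $m$ linear forms in $n$ variables, and put $d=m+n$. Write $\|\cdot\|$ for the distance to $\Z^m$. The \emph{uniform exponent} $\widehat\omega(A)$ is the supremum of the numbers $\omega$ such that
\[
\|Aq\|\le Q^{-\omega},\qquad 0<|q|\le Q
\]
has a solution $q\in\Z^n$ for every large $Q$. By Dirichlet's theorem $\widehat\omega(A)\ge n/m$, and equality holds for almost every $A$. For $n/m<\omega<\infty$ we consider
\[
\mathcal S(\omega)=\{A:\widehat\omega(A)=\omega\},\qquad
\mathcal S^{\ge}(\omega)=\{A:\widehat\omega(A)\ge\omega,\ Aq\notin\Z^m\text{ for all }q\in\Z^n\setminus\{0\}\}.
\]
Let $\lambda_1(t)\le\dots\le\lambda_d(t)$ be the successive minima of the lattice $\{(e^t(Aq+p),q):p\in\Z^m,\,q\in\Z^n\}$. As in \cite{DFSU}, $A$ is \emph{trivially singular} if $\lambda_{j+1}(t)/\lambda_j(t)\to\infty$ for some $j$. We write $\mathcal S^*(\omega)$ for the set of matrices in $\mathcal S(\omega)$ that are not trivially singular.

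Bugeaud, Cheung and Chevallier \cite[Problem 2]{BCC} asked for the Hausdorff dimensions of $\mathcal S(\omega)$ and $\mathcal S^\ge(\omega)$. For one linear form, bounds go back to Baker \cite{Baker} and Rynne \cite{Rynne}. The limiting problem of singular matrices was solved for vectors by Cheung \cite{Cheung} and by Cheung and Chevallier \cite{CC}. Kadyrov, Kleinbock, Lindenstrauss and Margulis \cite{KKLM} proved the general upper bound $mn-mn/d$, and Das, Fishman, Simmons and Urba\'nski \cite{DFSU} showed that it is sharp.

The paper \cite{DFSU} is the closest to ours. Building on Schmidt and Summerer \cite{SS} and Roy \cite{Roy}, it turns dimension problems into extremal problems for piecewise linear maps. It determines $\dH\mathcal S(\omega)$ for $d=3$, completing \cite{BCC}, and the packing dimension for $n\ge2$. For $n\ge2$ and $(m,n)\ne(2,2)$ it gives the orders of magnitude
\[
mn-\tfrac{mn}d-\dH\mathcal S(\omega)\asymp\sqrt{\omega-\tfrac nm}\quad(\omega\downarrow\tfrac nm),\qquad
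\dH\mathcal S(\omega)-(mn-2m)\asymp\tfrac1\omega\quad(\omega\to\infty).
\]
It leaves open the exact value, and whether the dimension is continuous and decreasing in $\omega$. More recently, Aggarwal and Ghosh \cite{AG} obtained upper bounds in weighted settings, Yang and Zhu \cite{YZ} treated weighted singular and Dirichlet improvable vectors, and Mirzadeh \cite{Mir} computed the dimension of $k$-singular matrices. None of these works gives the exact Hausdorff dimension at a finite exponent $\omega>n/m$ when $m,n\ge2$.

We consider systems with at least as many forms as variables. Our standing assumption is
\begin{equation}\label{H}
m\ge n\ge30.\tag{H}
\end{equation}
Put $\kappa=mω-n$, $\omega_1=(d-1)^2/(md-1)$ and $\omega_2=(d-1)/m$. Then $d-2<m\omega_1<m\omega_2$. Define
\begin{equation}\label{theta}
\theta(\omega)=
\begin{cases}
\left(\dfrac{\sqrt{m\omega-n}+\sqrt{d\omega}}{1+\omega}\right)^2,& n/m<\omega\le\omega_1,\\[3mm]
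\dfrac{(m-1)(d-1)}{d-1-\omega},&\omega_1<\omega<\omega_2,\\[3mm]
2m-\dfrac{d-1}{\omega},&\omega\ge\omega_2.
\end{cases}
\end{equation}

\begin{remark}
The number $30$ in \eqref{H} has not been optimized, and we do not settle the cases $n<30$. Section \ref{few} shows that it cannot be replaced by a number smaller than $7$.
\end{remark}

\begin{theorem}\label{main}
Assume \eqref{H} and let $n/m<\omega<\infty$.
\begin{enumerate}
\item $\dH\mathcal S^*(\omega)=mn-\theta(\omega)$.
\item If $m\le1+n^2/4$, then $\dH\mathcal S(\omega)=mn-\theta(\omega)$. This is a continuous decreasing function of $\omega$.
\item If $m>1+n^2/4$, the same formula holds except at two exponents, where the dimension is strictly larger:
\[
\dH\mathcal S\big(\tfrac n{m-1}\big)=mn-n,\qquad \dH\mathcal S(1)=mn-m+1.
\]
In particular, $\omega\mapsto\dH\mathcal S(\omega)$ is neither continuous nor monotone.
\item $\dH\mathcal S^\ge(\omega)=\max_{\omega'\ge\omega}\dH\mathcal S(\omega')$.
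\end{enumerate}
\end{theorem}

The first line of \eqref{theta} can be guessed from a first moment over records. Let $q_1,q_2,\dots$ be the vectors at which $\|Aq\|$ reaches a new minimum as $|q|$ grows, and let $a_k=\log|q_k|$. Each record has to last until the next one arrives, so $\|Aq_k\|$ is at most about $e^{-\omega a_{k+1}}$. For a random matrix this has probability about $e^{-(m\omega a_{k+1}-na_k)}$, and it depends on $A$ to precision $e^{-(a_k+\omega a_{k+1})}$. If the records were independent, the codimension would be the least possible value of
\begin{equation}\label{heur}
\limsup_{k\to\infty}\frac{\sum_{j\le k}(m\omega a_{j+1}-na_j)}{a_k+\omega a_{k+1}}.
\end{equation}

We take this scheme from Samanta \cite{Sam}. He decomposes a surviving ray of a heavy-tailed branching random walk at its record displacements, adds up their costs, and applies the inequality $\limsup_k(r_2+\dots+r_{k+1})/r_k\ge4$ for increasing sequences. Such inequalities are also classical in linear search \cite{BN,Gal}. When $n/m\ll\omega\ll1$, the quotient in \eqref{heur} is close to $m\omega$ times his, and indeed $\theta(\omega)\approx4m\omega$. Lemma \ref{records} below is the version that we need.

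The difficulty is that records are not independent. Consecutive records may lie in a small rational subspace and share their cost. When $m$ is large this can pay off, and it causes the two jumps. For the upper bound we show that, apart from two degenerate cases, sharing never helps. We do so with a family of linear functionals that increase along the trajectory. Potentials of a different form are used in \cite{DFSU,Mir}. For the lower bound we build a trajectory in which many old records stay visible at once, and whose cost is given by \eqref{heur} when $\omega<\omega_2$.

Section 2 proves the two bounds and part (i) of the theorem. Section 3 treats the two critical exponents, completes the proof, and gives the example for $n\le6$. Section 4 contains the proofs of the technical lemmas.

\section{Proof of Theorem \ref{main}(i)}

\subsection{Systems and their cost}

A \emph{system} is a continuous map $P=(P_1,\dots,P_d):[0,\infty)\to\R^d$ with finitely many linear pieces on each bounded interval, whose slopes $v_i=P_i'$ lie in $[0,1]$, such that $P_1\le\dots\le P_d$, $\sum_iP_i(t)=mt$, and
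\begin{equation}\label{cvx}
P_1+\dots+P_j\text{ is convex with integer slopes on every interval where }P_j<P_{j+1}.
\end{equation}
We call $P_{j+1}-P_j$ \emph{gap $j$}. It is \emph{open} when positive and \emph{closed} otherwise.

Derivatives are always taken away from the break points. At such a time the indices split into \emph{blocks} of equal coordinates. A block with $k$ indices and slope $v$ carries $\ell=kv$ \emph{moving} units and $f=k-\ell$ \emph{frozen} units. These are integers, with totals $m$ and $n$. Let $U_j$ and $F_j$ be the numbers of moving and frozen units in the blocks strictly above the block of $j$. Put
\[
C(t)=\int_0^t\sum_j(1-v_j)U_j\,ds,\qquad c(P)=\limsup_{t\to\infty}\frac{C(t)}t.
\]
We call $c(P)$ the \emph{cost} of $P$. The \emph{exponent} of $P$ is the number $\omega$ with $\limsup P_1(t)/t=1/(1+\omega)$.

\begin{theorem}[{\cite[Section 4]{DFSU}}]\label{VP}
For every $A$, the map $(\log\lambda_i(t))_{i\le d}$ is at bounded distance from a system. If $\mathcal F$ is a Borel family of systems closed under bounded perturbations, then the matrices corresponding to members of $\mathcal F$ form a set of Hausdorff dimension $mn-\inf_{P\in\mathcal F}c(P)$.
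\end{theorem}

The templates $(f_i(s))$ of \cite{DFSU} become systems under $t=sd/(mn)$, $P_i=f_i+s/n$, and their local contraction rate is $mn-C'$. The exponent of the system equals $\widehat\omega(A)$ \cite[Section 3.1]{DFSU}. Also, $P_1$ is bounded if and only if $Aq\in\Z^m$ for some nonzero $q\in\Z^n$. All families used below are Borel and closed under bounded perturbations.

Call $P$ \emph{admissible} if $P_1\to\infty$ and its exponent exceeds $n/m$. A time is a \emph{meeting time} if $P_1=P_2$, \emph{upper flat} if $P_2=P_d$, and \emph{lower flat} if $P_1=P_{d-1}$. By \eqref{cvx}, an admissible system has the following properties.
\begin{enumerate}[label=\textnormal{(\alph*)}]
\item While gap $1$ is open, $v_1$ equals first $0$ and then $1$. Since $v_1$ is eventually equal to neither, there are arbitrarily large meeting times.
\item If gap $2$ is eventually open, then eventually $v_1+v_2=1$. Hence $c(P)\ge m-1$, and the exponent is $1$ by (a).
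\item If gap $d-1$ is eventually open, then eventually $v_d=1$, so this gap is nondecreasing and $c(P)\ge n$. If there are also arbitrarily large lower flat times, then the exponent is $n/(m-1)$ and the gap tends to infinity.
\end{enumerate}
We say that $P$ is \emph{degenerate} if gap $2$ tends to infinity, or if both hypotheses of (c) hold. Degenerate systems correspond to trivially singular matrices.

The next two lemmas are deterministic statements about numbers and sequences. They are proved in Section 4. Put $\beta(u)=0$ if $\omega\le\omega_1$, and $\beta(u)=(\kappa-(m-1)(1-u))_+$ otherwise. Define
\[
\Theta(u)=\frac{m\omega+\kappa u/(1-u)+\beta(u)}{\omega+u},\qquad0\le u<1.
\]

\begin{lemma}\label{opt}
We have $\theta(\omega)=\min\Theta$. The function $\theta$ is continuous, and $\theta<m$ for $\omega<\omega_2$. A minimizer $u$ is described as follows.
\begin{enumerate}
\item If $\omega\le\omega_1$, then $u>0$, $\kappa=\theta(1-u)^2$, $\omega(m-\theta)=\theta u^2$ and $\kappa\le(m-1)(1-u)$.
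\item If $\omega_1<\omega<\omega_2$, then $\kappa=(m-1)(1-u)$.
\item If $\omega\ge\omega_2$, then $u=0$. In this case $\kappa+(d-1)/\omega\ge m+1$.
\end{enumerate}
\end{lemma}

\begin{lemma}\label{records}
Let $\vartheta<\theta(\omega)$, $\eta>0$ and $\gamma\in\R$. Let $0<a_1\le a_2\le\cdots$ tend to infinity, put $u_k=a_k/a_{k+1}$, and let $(y_k)$ be a bounded sequence. Suppose that every large $k$ satisfies one of the following.
\begin{description}
\item[\normalfont(R)] $y_{k+1}\ge(y_k+\kappa)u_k$ and $m\omega+(y_k+\kappa)u_k+\beta(u_k)\le\vartheta(\omega+u_k)$.
\item[\normalfont(I)] $y_{k+1}\ge y_k+\eta$.
\item[\normalfont(D)] $a_{k+1}y_{k+1}-a_ky_k\ge\gamma(a_{k+1}-a_k)$.
\end{description}
Then $\liminf y_k\ge\gamma$.
\end{lemma}

A step of type (R) is a record that pays its full price. The steps of types (I) and (D) will account for shared costs.

\subsection{Proof of the upper bound}

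\begin{proposition}\label{upper}
Let $\omega>n/m$. Every nondegenerate admissible system with exponent at least $\omega$ satisfies $c(P)\ge\theta(\omega)$.
\end{proposition}

Suppose not. Since $\theta$ is continuous, we may lower $\omega$ slightly and find $\varepsilon>0$ such that, with $\theta=\theta(\omega)$ and $\vartheta=\theta-\varepsilon$,
\begin{equation}\label{stand}
(1+\omega)P_1(t)\le t,\qquad C(t)\le\vartheta t
\end{equation}
for all large $t$. From now on all times are large. Define
\[
W_j=\sum_{i>j}(P_i-P_j),\qquad E=C-m(t-P_1).
\]
Then $W_1\ge W_2\ge\dots\ge0$, with $W_j=W_{j+1}$ when gap $j$ is closed. By \eqref{stand},
\[
W_1=mt-dP_1\ge\kappa P_1>0,\qquad W_2=mt-P_1-(d-1)P_2 .
\]
In particular $P_1<P_d$, and $W_2\ge\kappa P_1$ at meeting times.

We have $W_j'=(1-v_j)U_j-v_jF_j$ and $m(t-P_1)=W_1+nP_1$. So, for any weights $w_j\in[0,1]$,
\begin{equation}\label{der}
\Big(E-\sum_{j\ge2}w_jW_j\Big)'=v_1(F_1-n)+\sum_{j\ge2}\big[w_jv_jF_j+(1-w_j)(1-v_j)U_j\big].
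\end{equation}
The first term vanishes when $v_1\in\{0,1\}$. At such times all these functionals are nondecreasing. For $J\subset\{2,\dots,d-1\}$ write $N_J=E-\sum_{j\in J}W_j$, and let $N$ be $N_J$ for $J=\{2\}\cup\{m+2,\dots,d-1\}$. Then $N=C-m(t-P_1)$ at upper flat times and $N=C-nP_d$ at lower flat times.

\begin{lemma}\label{local}
At times when $P_1<P_d$ the following hold.
\begin{enumerate}
\item Let $k$ be the size of the lowest block and $r=1+|J\cap[2,k]|$. If $r\ge k-m+1$, then $N_J'\ge(r-1)(n-r)v_1$.
\item $N'\ge0$, and $N'\ge(n-2)v_2$ at times that are not flat.
\item If $s<s'$ are flat times with no flat time between them, then $N(s')-N(s)\ge(m-2)\int_s^{s'}(1-v_{d-1})$.
\end{enumerate}
\end{lemma}

The proof is in Section 4. Part (i) with $J=\{2,\dots,n\}$ gives
\begin{equation}\label{apriori}
W_2+\dots+W_n\le E+O(1).
\end{equation}

\subsubsection{Large exponents}

Let $\omega\ge\omega_2$, and put $R=E-W_2$. Then $C=R+2mt-(m+1)P_1-(d-1)P_2$, and $R\ge W_3-O(1)$ by \eqref{apriori}.

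Since $\omega>1$, gap $2$ closes at arbitrarily large times. Take a meeting time $t'$, and let $s\le t'$ be the last time at which gap $2$ is closed. By \eqref{cvx} there is $T\in[s,t']$ such that $v_1+v_2=0$ on $(s,T)$ and $v_1+v_2\ge1$ on $(T,t')$. Put $a=P_1(T)$, $b=P_2(T)$ and $a'=P_1(t')\ge b$. Then
\[
T\ge t'-(2a'-a-b)\ge(\omega-1)a'+a+b\ge\omega b+a.
\]
Using $2m-\theta=(d-1)/\omega$, \eqref{stand} and Lemma \ref{opt}(iii), we get
\begin{equation}\label{big}
R(T)\le(m+1)a+(d-1)b-\tfrac{d-1}\omega T-\varepsilon T\le\kappa a-\varepsilon T.
\end{equation}

If $T=s$, then
\[
W_3(T)=W_2(T)\ge(m\omega-d+1)b+(m-1)a\ge\kappa a,
\]
so $R(T)\ge\kappa a-O(1)$. If $T>s$, let $t\le s$ be the last meeting time. Then $v_1=0$ on $(t,T)$ by (a), and \eqref{der} gives
\[
R(T)\ge R(s)=N_{\{3\}}(s)\ge N_{\{3\}}(t)\ge W_2(t)-O(1)\ge\kappa a-O(1).
\]
In both cases we contradict \eqref{big} when $t'$ is large.

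\medskip
In the remaining cases $\omega<\omega_2$, so $\theta<m$ and $\kappa<m-1$. Put
\[
\alpha=\omega(m-\theta),\qquad X=\theta-\alpha,\qquad Y=X-\kappa .
\]
Then $m-X=(1+\omega)(m-\theta)>0$, and \eqref{stand} gives
\begin{equation}\label{viable}
E\le XP_1-\varepsilon t,\qquad\text{and}\qquad E-W_2\le YP_1-\varepsilon t\ \text{ at meeting times}.
\end{equation}
If $\omega\le\omega_1$, Lemma \ref{opt}(i) gives $Y=2\theta u(1-u)$, and hence
\begin{equation}\label{Y}
Y^2=4\kappa\alpha,\qquad0<Y<m/2.
\end{equation}

\subsubsection{The case $Y<n-2$}

The closure of a component of $\{P_1<P_2\}$ that contains an upper flat time will be called an \emph{upper interval}. The convex hull of the lower flat times in one component of $\{P_{d-1}<P_d\}$ will be called a \emph{lower interval}. These intervals are compact, by (a) and nondegeneracy, and their endpoints are meeting times. They do not overlap, because an upper interval has no meeting time in its interior and a lower interval contains no upper flat time.

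Between any two consecutive intervals lies a \emph{passage}, possibly of length zero, with no flat time in its interior. If there is an unbounded passage, we cut it at meeting times. The endpoints form a nondecreasing sequence $t_k\to\infty$. Put $a_k=P_1(t_k)$ and $y_k=M_k/a_k$, where $M_k=N(t_k)$ with two exceptions.
\begin{itemize}
\item At the right end of an upper interval, $M_k=N(r)$, where $r$ is its last upper flat time.
\item At the left end of a lower interval, $M_k=N(t_k)-\frac12(m-2)\kappa a_k$.
\end{itemize}
The sequence $(y_k)$ is bounded, and $y_k\le Y$ by \eqref{viable}. For one step we write $t,t',a,a',y,y'$ in place of $t_k,t_{k+1}$ and so on, and $u=a/a'$.

\emph{Upper intervals.} Here $P_1$ is constant up to a time $T$ and then has slope $1$. Thus $T=t'-(a'-a)\ge\omega a'+a$. By \eqref{der}, $N+W_2$ is nondecreasing on $[t,t']$, and $W_2(r)=0$. So $N(r)\ge(y+\kappa)a$, that is, $y'\ge(y+\kappa)u$. We claim that
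\[
E(T)\ge N(T)+W_2(T)\ge(y+\kappa)a+\big(mT-a-(d-1)a'\big)_+ .
\]
If $r\le T$, this follows from $N(T)\ge N(r)$ and $P_2(T)\le a'$. If $r>T$, the last term vanishes, since $mT-a\le mr-P_1(r)=(d-1)P_2(r)\le(d-1)a'$. This proves the claim. Now \eqref{stand} gives
\[
(m-\vartheta)T-ma+(y+\kappa)a+\big(mT-a-(d-1)a'\big)_+\le0 .
\]
The left side increases with $T$. Replacing $T$ by $\omega a'+a$ and dividing by $a'$ gives (R).

\emph{Passages.} By Lemma \ref{local}(ii), $N(t')-N(t)\ge(n-2)(a'-a)$. If lower flat times eventually stop occurring, every late passage therefore satisfies (D) with $\gamma=n-2>Y$. This contradicts Lemma \ref{records}.

So assume that there are infinitely many lower intervals. Consider a passage ending at one of them. Then $M_k=N(r)$, where $r$ is the last flat time of the preceding interval. Gap $d-1$ is closed at some time in $[r,t']$, equals $W_1(t')\ge\kappa a'$ at $t'$, and has slope at most $1-v_{d-1}$. Lemma \ref{local}(iii) gives
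\begin{equation}\label{enter}
N(t')-N(r)\ge(m-2)\kappa a'.
\end{equation}
Averaging this with the previous bound shows that every passage satisfies (D) with $\gamma=(n-2)/2$.

Inequality \eqref{enter} also restricts the parameters. Indeed $E(t')=N(t')+(n-1)W_1(t')$, so \eqref{viable} gives $(d-4)\kappa\le Y$. As $Y<m-\kappa$, we get $\kappa<1$, and so $\omega<\omega_1$. We have $\alpha\le m\omega/(1+\omega)$, and \eqref{Y} yields
\[
Y\le\frac{4\alpha}{d-4}\le\frac{4\omega}{1+\omega}<4,\qquad
(1+\omega)(n-\theta)=n\omega-2\kappa-Y\ge(n-5)\omega .
\]
In particular $Y<\gamma$ and $n-\theta\ge(n-5)\alpha/m>0$.

\emph{Lower intervals.} Here $v_d=1$ up to a time $T\in[t,t']$, and $v_d=0$ afterwards. While $v_d=1$ we have $C'\ge n$. Hence $\theta T\ge C(T)\ge N(t)+nP_d(t')$. Also $P_d(t')\ge(1+\kappa)a'$, and
\[
T-P_d(t')=t-P_d(t)=\frac{na-(m-1)W_1(t)}m\le(\omega-\kappa)a .
\]
Combining these bounds with $\theta(1+\omega)=n+2\kappa+Y$, we find
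\[
(n-\theta)(1+\kappa)(a'-a)\le\big(Y-(n-2)\kappa\big)a-N(t)\le(Y-y)a .
\]
So $u$ is bounded away from $0$, and
\[
y\Big(\frac1u-1\Big)\le\frac{Y^2}{4(n-\theta)}=\frac{\kappa\alpha}{n-\theta}\le\frac{(m-2)\kappa}4 .
\]
Since $y'\ge(y+\frac12(m-2)\kappa)u$, we obtain $y'-y\ge\frac14(m-2)\kappa u$. This is (I). Lemma \ref{records} gives $\liminf y_k\ge\gamma>Y$, a contradiction.

\subsubsection{The case $Y\ge n-2$}

As $Y<m-\kappa=d-m\omega$, we now have $\omega<1+2/m<\omega_1$. By \eqref{Y}, $m\ge2n-3\ge57$. Put
\[
x_0=\min\{X,m-4\},\qquad D=m-1-x_0,\qquad h=\lfloor m/2\rfloor .
\]
Then $3\le D\le m-1$ and $D\ge\frac34(m-X)$. Since $\alpha=(m-X)\omega/(1+\omega)$ and $Y\ge28$,
\begin{equation}\label{num}
\frac{Y^2}\kappa=4\alpha\le2.8D,\qquad\frac Y\kappa\le\frac D{10},\qquad\frac{m-1}{h-2}\le2.2 .
\end{equation}
We also have $Y<6\kappa$. Otherwise $Y^2\le4\kappa(n+\kappa)$ would give $Y\le3n/4$.

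If the lowest block has size $k$, then \eqref{apriori} and \eqref{viable} give $(\min\{k,n\}-2)\kappa\le Y$. Hence $k\le7$ and $k-1<D$. Lemma \ref{local}(i) now applies with $J=\{2,\dots,d-1\}$, and we conclude that
\begin{equation}\label{sums}
\sum_{j\ge2}W_j\le XP_1,\qquad\text{and}\qquad\sum_{j\ge3}W_j\le YP_1\ \text{ at meeting times}.
\end{equation}

We use the functional
\[
M=E-\frac12\sum_{j>h}W_j .
\]
Suppose that $v_1<1$, and that the lowest block has $\ell$ moving and $f\ge1$ frozen units. As $\ell\le k-1$ and $U_1=m-\ell$, formula \eqref{der} gives
\begin{equation}\label{slow}
M'\ge\frac fk\big((k-1)U_1-\ell\big)\ge(m-k)v_1,\qquad\text{where }m-k>x_0 .
\end{equation}
Thus $M$ is nondecreasing at all times.

Let $[T,t']$ be a maximal interval on which $v_1=1$, and let $t\le T$ be the last meeting time. By (a), $t'$ is a meeting time and $v_1=0$ on $(t,T)$. We call $[t,t']$ a \emph{cycle}. Cycles do not overlap, and $v_1<1$ outside them. Put $a=P_1(t)$ and $a'=P_1(t')$. Since $T\ge\omega a'+a$ and $C(T)\ge m(T-a)+M(t)$,
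\begin{equation}\label{peak}
m\omega a'+M(t)\le\vartheta(\omega a'+a).
\end{equation}

Just after $t'$ the lowest block contains a frozen unit. We trace it backwards through the cycle. Put $s_1=t'$. For $j=2,\dots,h-1$, let $s_j$ be the last time in $[t,s_{j-1}]$ at which gap $j$ is closed. Let $p$ be the first $j$ for which there is no such time, with $p=h$ if there always is one. Put $s_p=t$, and let $j(s)=j$ on $(s_j,s_{j-1})$. Then
\begin{equation}\label{K}
\text{gap $j$ is open and }\sum_{i\le j}(1-v_i)\ge1\qquad\text{whenever }j=j(s)<h .
\end{equation}
This follows by induction on $j$. The sum is positive just after $s_{j-1}$, and by \eqref{cvx} it is a nonincreasing integer while gap $j$ is open.

The function $V(s)=W_{j(s)}(s)$ is continuous, with $V(t)=W_p(t)$ and $V(t')=W_2(t')\ge\kappa a'$. By \eqref{der}, $e:=M'-V'\ge0$ on the cycle. Writing $\Delta M=M(t')-M(t)$, we have
\begin{equation}\label{sweep}
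\Delta M\ge\kappa a'-W_p(t)+\int_t^{t'}e .
\end{equation}
If $\int e\ge W_p(t)$, the cycle pays the full price $\kappa a'$. The next lemma, proved in Section 4, treats the other cycles.

\begin{lemma}\label{short}
If $\int_t^{t'}e<W_p(t)$, then
\[
(m-1)(a'-a)\le\Delta M+\Gamma a,\qquad\text{where }\Gamma=2+\frac{4.4\,Y}{n-1}.
\]
\end{lemma}

Consider such a cycle. If $p<h$ and $p-2<D$, then \eqref{der} and \eqref{K} give $M'\ge m+1-p>x_0$ on $(T,t')$. Otherwise $p-2\ge D/2.2$. Then $W_p(t)\le Ya/(p-2)\le0.22\kappa a$ by \eqref{sums} and \eqref{num}, and \eqref{sweep} gives
\[
\Delta M-\kappa(a'-a)\ge0.78\kappa a .
\]
Eliminating $a$ between this and Lemma \ref{short}, we get
\[
\Delta M\ge\frac{\Gamma\kappa+0.78\kappa(m-1)}{\Gamma+0.78\kappa}\,(a'-a).
\]
The fraction exceeds $x_0$, because \eqref{num} gives $\Gamma(x_0-\kappa)\le\Gamma Y\le0.63\kappa D<0.78\kappa D$.

Let $(t_k)$ list the endpoints of the cycles, continued by meeting times if there are only finitely many. Put $a_k=P_1(t_k)$ and $y_k=M(t_k)/a_k-\kappa$. A cycle that pays the full price satisfies (R), by \eqref{peak} and \eqref{sweep}. By \eqref{slow} and the last paragraph, all other steps satisfy (D) with a common constant larger than $x_0-\kappa$. Lemma \ref{records} gives $\liminf M(t_k)/a_k>x_0$. As $M\le XP_1$, we must have $x_0=m-4$. So
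\[
D=3,\qquad4\alpha\le8.4,\qquad Y\le0.3\kappa,\qquad M(t_k)\ge(m-4)a_k\ \text{ for large }k .
\]

Finally, we use the fact that gap $2$ does not tend to infinity. There are arbitrarily large times $r$ with $W_2(r)\le W_3(r)+O(1)$. By \eqref{sums} they are not meeting times, so each lies in a cycle $[t,t']$. Since $N_{\{3\}}$ and $N_{\{2\}}$ are nondecreasing on the cycle,
\[
Ya'-\varepsilon t'\ge N_{\{2\}}(t')\ge N_{\{3\}}(t)-O(1)\ge(m-4-Y)a-O(1).
\]
Thus $Ya'\ge(\kappa-4)a$. On the other hand, \eqref{peak} gives $\alpha a'\le(\theta-m+4)a\le4a$. Therefore
\[
Y^2/4=\kappa\alpha\le4Y+4\alpha\le4Y+8.4,
\]
which is false for $Y\ge28$. This proves Proposition \ref{upper}. \qed

\subsection{Proof of the lower bound}

\begin{proposition}\label{lower}
For every $\omega>n/m$ there is a system with exponent $\omega$ and cost at most $\theta(\omega)$ in which every gap closes at arbitrarily large times.
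\end{proposition}

Let $u$ be the minimizer in Lemma \ref{opt}. Put $a_k=u^{-k}$ if $\omega<\omega_2$. Otherwise put $a_k=K^{k^2}$, where $K$ is a large constant. As in the combined graphs of \cite{SS,Roy}, the $k$th record is represented by a broken line. Define
\[
L_k(t)=\max\{a_k,\,t-\omega a_{k+1}\},\qquad T_k=a_k+\omega a_{k+1},\qquad g_t(z)=dz-\sum_{i\ge1}(z-L_i(t))_+ .
\]
Line $k$ is frozen until $T_k$ and then moves with slope $1$. The remaining coordinates will share a common level $z(t)$. The following lemma, proved in Section 4, limits the number of lines below that level.

\begin{lemma}\label{fit}
For each $k\ge1$ there is $z_k\le a_{k+2}$ such that $g_{T_k}(z_k)\ge mT_k$ and $z_k\le L_i(T_k)$ for all $i\le k-m$. If $\omega<\omega_2$, one can take $z_k\le a_{k+1}$.
\end{lemma}

Put $T_0=0$. For $t\in[T_{k-1},T_k]$, keep in $g_t$ only the lines with $k-m\le i\le k+1$. The resulting function of $z$ is strictly increasing. Let $z(t)$ be the point where it equals $mt$. By the lemma, the two definitions of $z(T_k)$ agree, and $z(T_k)\le z_k$.

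At most $m$ of the kept lines are moving and at most two are frozen, so $0\le z'\le1$. It follows from the lemma that the discarded lines lie on or above $z(t)$ throughout $[T_{k-1},T_k]$. Call line $i$ \emph{active} if $L_i(t)<z(t)$. Let $P(t)$ consist of the active lines in increasing order, followed by copies of $z(t)$. While gap $j$ is open, the lowest $j$ coordinates are a fixed set of lines. Hence \eqref{cvx} holds and $P$ is a system.

For large $t$ we have $\min_iL_i(t)\le t/(1+\omega)$, with equality at $t=(1+\omega)a_k$. Since $z(t)\ge mt/d$, this minimum is $P_1(t)$, and the exponent is $\omega$. Line $k$ leaves the top block at a time $\sigma_k<T_k$ with $z(\sigma_k)=a_k$, and it is the lowest coordinate at $T_k$. So every gap closes during $[\sigma_k,T_k]$.

Only active frozen lines contribute to $C'$. Line $k$ contributes $m$ minus the number of moving lines below it. Its total contribution up to a time $t\in[\sigma_k,T_k]$ is therefore
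\[
mt-da_k+\sum_{i<k}(a_k-L_i(t))_+ ,
\]
because this expression has the right slope and vanishes at $\sigma_k$. At $T_k$ it equals $m\omega a_{k+1}-na_k$, the term in \eqref{heur}.

Among the later lines, only line $k+1$ can be active at $T_k$, and only if $\omega\ge\omega_2$. In that case $L_i(T_k)\ge a_{k+1}$ for $i<k$, so this line has contributed $\beta(a_k/a_{k+1})a_{k+1}$. Summing, and using $a_k/a_{k+1}\to u$, we obtain
\[
\frac{C(T_k)}{T_k}\le\frac{m\omega a_{k+1}+\kappa\sum_{j\le k}a_j+\beta(a_k/a_{k+1})a_{k+1}}{\omega a_{k+1}+a_k}\longrightarrow\Theta(u)=\theta(\omega).
\]
On $(T_{k-1},T_k)$ no line starts to move, so $C'$ is nondecreasing there. Thus $C(t)/t$ is largest at an endpoint, and $c(P)\le\theta(\omega)$. This proves Proposition \ref{lower}. \qed

\medskip
Theorem \ref{main}(i) follows from Theorem \ref{VP} and Propositions \ref{upper} and \ref{lower}.

\section{Critical cases: $\omega=n/(m-1)$ and $\omega=1$}

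\subsection{Jumps at criticality}

Propositions \ref{upper} and \ref{lower} together show that $\theta$ is nondecreasing. By \eqref{theta} it is then strictly increasing.

By (b) and (c), a degenerate system either has exponent $1$ and cost at least $m-1$, or has exponent $n/(m-1)$ and cost at least $n$. Both bounds are attained, by the systems
\[
P_1=P_2=\frac t2,\quad P_3=\dots=P_d=\frac{(m-1)t}{d-2}\qquad(m>n)
\]
and
\[
P_1=\dots=P_{d-1}=\frac{(m-1)t}{d-1},\quad P_d=t .
\]
The second describes, for example, a typical matrix with one zero row.

It remains to compare these costs with $\theta$. Both exponents are smaller than $\omega_1$. For $m>n$,
\[
\theta(1)=\tfrac12\big(m+\sqrt{m^2-n^2}\big),
\]
which exceeds $m-1$ if and only if $4(m-1)>n^2$. Next, for $\omega\le\omega_1$ the number $\sqrt\theta$ is the positive root of
\begin{equation}\label{quad}
(1+\omega)x^2-2\sqrt\kappa\,x-n=0 .
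\end{equation}
At $\omega=n/(m-1)$ we have $\kappa=\omega$. So $\theta>n$ if and only if $n\omega<2\sqrt{n\omega}$, which again means $4(m-1)>n^2$. Theorem \ref{VP} now gives parts (ii) and (iii).

The set $\mathcal S^\ge(\omega)$ corresponds to the admissible systems with exponent at least $\omega$. The nondegenerate ones cost at least $\theta(\omega)$, and the degenerate ones have just been described. This gives (iv) and completes the proof of Theorem \ref{main}. \qed

\subsection{Failure for few variables}\label{few}

In this subsection we drop \eqref{H} and let $m>n\ge2$. Put $\rho=(m-1)/(n-1)$, and choose a very sparse sequence of numbers $a$. Define
\[
P_1(t)=\max\{a,\,t-\rho a\}\quad\text{on each }[2a,2\rho a],\qquad P_1(t)=t/2\quad\text{elsewhere},
\]
and let $P_2=t-P_1$ and $P_3=\dots=P_d=(m-1)t/(d-2)$. This is a system with exponent $1$. Gap $2$ closes at the times $(1+\rho)a$, so no gap tends to infinity.

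The rate $C'$ equals $m$ on the intervals $(2a,(1+\rho)a)$ and $m-1$ elsewhere. Hence
\[
c(P)=m-1+\frac{\rho-1}{\rho+1}=m-\frac{2(n-1)}{d-2}.
\]
As $m\to\infty$ we have $m-\theta(1)\sim n^2/(4m)$. Moreover $8(n-1)>n^2$ for $2\le n\le6$. For these $n$ and all large $m$, Theorem \ref{VP} therefore gives $\dH\mathcal S^*(1)>mn-\theta(1)$.

\section{Proof of Technical Lemmas}

\subsection{Proof of Lemmas \ref{opt} and \ref{records}}

The numerator of $\Theta$ is convex. So $u$ is a minimizer if $\Theta(u)$ lies between the one-sided derivatives of the numerator at $u$. At $u=0$ only the right derivative matters.

Let $G(u)=m\omega+\kappa u/(1-u)$. The function $\psi(u)=G'(u)(\omega+u)-G(u)$ is increasing. For $\omega<\omega_2$ put $u_0=1-\kappa/(m-1)\in(0,1)$. Then
\[
G(u_0)=d-1,\qquad\omega+u_0=\frac{d-1-\omega}{m-1},\qquad G'(u_0)=\frac{(m-1)^2}\kappa .
\]
Consequently $\psi(u_0)$ has the sign of $\omega_1-\omega$.

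Let $\omega\le\omega_1$. Since $\kappa<m$, the left side of \eqref{quad} is negative at $x=\sqrt\kappa$. So $u=1-\sqrt{\kappa/\theta}\in(0,1)$, and \eqref{quad} becomes $\omega(m-\theta)=\theta u^2$. It follows that $G'(u)=\theta$ and $G(u)=\theta(\omega+u)$. Thus $u$ is a minimizer and $\psi(u)=0$. Hence $u\le u_0$, with equality at $\omega_1$.

Let $\omega_1<\omega<\omega_2$. Then $\Theta(u_0)=\theta<m$. The left derivative of the numerator at $u_0$ is less than $\theta$, because $\psi(u_0)<0$. The right derivative exceeds $2(m-1)$.

Let $\omega\ge\omega_2$. Then $\Theta(0)=\theta$, and the right derivative at $0$ is $\kappa+m-1$. The required inequality is $m\omega+(d-1)/\omega\ge d+1$. It holds at $\omega_2$, and its left side increases from there on. Finally, the last two formulas in \eqref{theta} both equal $m$ at $\omega_2$. This proves Lemma \ref{opt}.

For Lemma \ref{records}, consider the compact set of pairs $(y,u)$ with $|y|\le\sup_k|y_k|$ and $0\le u\le1$ that satisfy the second inequality in (R). On this set $(y+\kappa)u>y$. Otherwise $u<1$ and $(y+\kappa)u\ge\kappa u/(1-u)$, which would give $\Theta(u)\le\vartheta$. So, after reducing $\eta$, (R) implies (I).

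Condition (D) says that $y_{k+1}-y_k\ge(1-u_k)(\gamma-y_k)$. Fix $\gamma'<\gamma$. If $y_k\ge\gamma'$ for one large $k$, then the same holds for all later $k$. If not, $(y_k)$ is eventually nondecreasing and bounded. Then (I) occurs only finitely often and $\sum_k(1-u_k)<\infty$. Hence $\prod_ku_k>0$, contrary to $a_k\to\infty$. \qed

\subsection{Proof of Lemma \ref{local}}

(i) We may assume that $v_1>0$. Let the lowest block have $\ell$ moving and $f$ frozen units, and put $U=m-\ell$. Keeping only its terms in \eqref{der}, we get $N_J'\ge v_1(Q-n)$, where
\[
Q=r(n-f)+(k-r)fU/\ell .
\]
If $r>f$, then $Q\ge r(n+1-r)$. If $r\le f$, then $k-r\ge\ell$, and the hypothesis reads $U\ge f+1-r$. Hence
\[
Q\ge r(n-f)+f(f+1-r)=r(n+1-r)+(f-r)(f-r+1)\ge r(n+1-r).
\]
Finally, $r(n+1-r)-n=(r-1)(n-r)$.

(ii) For $N$ we have $r=1$ if $k=1$, and $r=\max\{2,k-m+1\}\le n$ otherwise. So $N'\ge0$ by (i). If $2\le k\le d-2$, then $2\le r\le n-1$ and $N'\ge(n-2)v_2$.

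It remains to treat $P_1<P_2<P_d$ with $v_2>0$. Now let $k,\ell,f$ refer to the block of $2$. It contains $r=\max\{1,k-m+1\}\le n-1$ indices of $J$. Above it are $F=n-1+v_1-f$ frozen units and $U=m-v_1-\ell$ moving units. Then $N'\ge v_2Q$ with $Q=rF+(k-r)fU/\ell$. There are three cases.
\begin{itemize}
\item If $r>f$, then $Q\ge r(n-r)$.
\item If $r\le f$ and $U\ge1$, then $Q\ge F+f$.
\item If $U=0$, then $F\ge1$ and $r\ge f+1-v_1$, so $Q\ge rF\ge r+F-1$.
\end{itemize}
In each case $Q\ge n-1$.

(iii) The proof of (ii) uses only $m,n\ge3$. The map $P_i^*=t-P_{d+1-i}$ is a system with $m$ and $n$ exchanged. It has the same function $C$, and its upper and lower flat times are exchanged. Its functional $N^*$ therefore equals $N$ at all flat times. Apply (ii) to $P^*$, noting that $v_2^*=1-v_{d-1}$. \qed

\subsection{Proof of Lemma \ref{short}}

If $V(r)=0$ at some time $r$ in the cycle, then $\int_t^re=M(r)-M(t)+W_p(t)\ge W_p(t)$. So the hypothesis implies that $P_h<P_d$ whenever $j(s)=h$.

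Put $H=m+1-h$. Then $H>m/2$ and $H\ge n-1$. With $j=j(s)$, define the continuous function
\[
Z(s)=\sum_{2\le i<j}(P_j-P_i),\qquad Z(t')=0 .
\]
By \eqref{der}, $e\ge\sum_{2\le i<j}(1-v_i)U_i$. Indices $i<j$ outside the block of $j$ have $U_i\ge H$. Therefore $Z'\le e/H$. We claim that
\begin{equation}\label{claim}
(m-1)v_1\le M'-Z'+\Big(\frac{p-1}H+\frac{2(m-1)}{n-1}\mathbf 1_{\{p=h\}}\Big)e .
\end{equation}
This is clear when $v_1=0$, so let $v_1=1$.

Suppose first that the conclusion of \eqref{K} holds for $j$. Put $\varphi=\sum_{2\le i<j}(1-v_i)$. Then $v_j\le\varphi$ and $U_j\ge m+1-j\ge H$. Thus $e\ge H\varphi$ and $M'\ge m+1-j$. Also
\[
Z'=\varphi-(j-2)(1-v_j)\le(j-1)\varphi-(j-2).
\]
So $M'-Z'\ge m-1-(j-1)e/H$, which gives \eqref{claim}.

Otherwise $j=p=h$, and it suffices to show that $2e\ge n-1$. Let $q<d$ be the largest index in the block of $h$. Write $v=v_h$, $U=U_h$ and $F=F_h$. If $q=h$, then no frozen unit lies at or below $h$, and $e\ge vF=n$. If $q>h$, put $S=(q-h+1)v$. Then $S+U\ge H$, and \eqref{der} gives
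\[
2e\ge U\big(n-F-(1-v)\big)+FS,\qquad n-F\ge2(1-v).
\]
Again there are three cases.
\begin{itemize}
\item If $U=0$, then $F\ge1$ and $2e\ge S\ge H$.
\item If $U\ge1$ and $S\ge1$, then $2e\ge(n-F-1)+F$.
\item If $S<1$, then $U\ge H$ and $v<\frac12$. So $n-F\ge2$ and $2e\ge H$.
\end{itemize}
This proves \eqref{claim}.

Now integrate \eqref{claim} over the cycle and use $\int e<W_p(t)$. For $i<p$ we have $W_i-W_p\ge(d-p+1)(P_p-P_i)\ge H(P_p-P_i)$. Hence, by \eqref{sums},
\[
Z(t)+\frac{p-1}HW_p(t)\le\frac1H\sum_{i=2}^pW_i(t)\le\frac{Xa}H\le2a .
\]
If $p=h$, then \eqref{sums} and \eqref{num} also give $(m-1)W_h(t)\le2.2Ya$. The lemma follows. \qed

\subsection{Proof of Lemma \ref{fit}}

If $\omega\ge\omega_2$, take $z_k=T_k-\omega a_k$. Only lines $k$ and $k+1$ can lie below it. So $g_{T_k}(z_k)\ge(d-2)z_k\ge mT_k$ and $z_k\le a_{k+2}$, once $K$ is large.

If $1\le\omega<\omega_2$, take $z_k=a_{k+1}$. Only line $k$ lies below it, and by Lemma \ref{opt},
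\[
g_{T_k}(z_k)-mT_k=\big((m-1)(1-u)-\kappa\big)a_{k+1}\ge0 .
\]

Let $\omega<1$. Lemma \ref{opt}(i) gives $n=\theta(2u-1+\omega)$ and $m=\theta(1+u^2/\omega)$. We have $L_{k-r}(T_k)=T_k-\omega u^ra_{k+1}$ for $0\le r<k$. Take $z_k=T_k-qa_{k+1}$, where $q=\max\{\omega+u-1,\ \omega u^m\}$. The upper bounds on $z_k$ hold, and it remains to prove that
\begin{equation}\label{last}
dq+\sum_{r\ge0}(\omega u^r-q)_+\le n(\omega+u).
\end{equation}

Suppose that $q=\omega+u-1$. Then $u>1-\omega$, so
\[
\omega u^r-q=(1-u)\Big(1-\omega\sum_{i<r}u^i\Big)\le(1-u)(1-\omega)^r .
\]
The sum in \eqref{last} is thus at most $(1-u)/\omega$. Since $q<u$ and $n=\theta(u+q)$, we have $\theta u\ge n/2$. Hence
\[
n(\omega+u)-dq=n-mq=\frac{\theta u(1-u)(\omega+u)}\omega\ge\frac{1-u}\omega .
\]

Suppose that $q=\omega u^m$. The left side of \eqref{last} is then $n\omega u^m+\omega\sum_{r<m}u^r$. If $u\le2/3$, this is at most $n\omega$. If $u>2/3$, then $n\ge\theta(2u-1)\ge\theta u(1-u)=\kappa u/(1-u)$. The left side is now at most
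\[
\omega\big(1+u+(d-2)u^2\big)\le n\omega+(n+\kappa)u^2\le n\omega+nu .
\]
This proves \eqref{last} and the lemma. \qed

\section{Discussion}

For $m\ge n$, we have not determined the dimension when $n<30$. The example of Section \ref{few} stops improving on $\theta$ for large $m$ at $n=7$, and it is natural to ask whether Theorem \ref{main} holds for all $m\ge n\ge7$. For $n\le6$ the answer must take account of long runs of records lying in one rational plane. It would also be interesting to prescribe the ordinary exponent together with the uniform one, which amounts to restricting the ratios $u_k$ in Lemma \ref{records}.

\begin{thebibliography}{99}
\bibitem{AG} G. Aggarwal and A. Ghosh, On the packing dimension of weighted singular matrices on fractals, arXiv:2412.11658.
\bibitem{Baker} R. C. Baker, Singular $n$-tuples and Hausdorff dimension, \emph{Math. Proc. Cambridge Philos. Soc.} 81 (1977); part II, 111 (1992).
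\bibitem{BN} A. Beck and D. J. Newman, Yet more on the linear search problem, \emph{Israel J. Math.} 8 (1970), 419--429.
\bibitem{BCC} Y. Bugeaud, Y. Cheung and N. Chevallier, Hausdorff dimension and uniform exponents in dimension two, \emph{Math. Proc. Cambridge Philos. Soc.} 167 (2019), 249--284.
\bibitem{Cheung} Y. Cheung, Hausdorff dimension of the set of singular pairs, \emph{Ann. of Math.} 173 (2011), 127--167.
\bibitem{CC} Y. Cheung and N. Chevallier, Hausdorff dimension of singular vectors, \emph{Duke Math. J.} 165 (2016), 2273--2329.
\bibitem{DFSU} T. Das, L. Fishman, D. Simmons and M. Urba\'nski, A variational principle in the parametric geometry of numbers, \emph{Adv. Math.} 437 (2024), 109435.
\bibitem{Gal} S. Gal, \emph{Search Games}, Academic Press, 1980.
\bibitem{KKLM} S. Kadyrov, D. Kleinbock, E. Lindenstrauss and G. A. Margulis, Singular systems of linear forms and non-escape of mass in the space of lattices, \emph{J. Anal. Math.} 133 (2017), 253--277.
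\bibitem{Mir} S. Mirzadeh, Exact dimensions for $k$-singularity and arbitrary windows of successive minima, arXiv:2611.30847.
\bibitem{Roy} D. Roy, On Schmidt and Summerer parametric geometry of numbers, \emph{Ann. of Math.} 182 (2015), 739--786.
\bibitem{Rynne} B. P. Rynne, A lower bound for the Hausdorff dimension of sets of singular $n$-tuples, \emph{Math. Proc. Cambridge Philos. Soc.} 107 (1990).
\bibitem{Sam} R. J. Samanta, A sharp phase transition for killed branching random walks with heavy-tailed displacements, arXiv:2609.32480.
\bibitem{SS} W. M. Schmidt and L. Summerer, Parametric geometry of numbers and applications, \emph{Acta Arith.} 140 (2009), 67--91.
\bibitem{YZ} B. Yang and T. Zhu, Exponent of convergence for Hausdorff dimension of Dirichlet-improvable vectors, arXiv:2609.35009.
\end{thebibliography}

\end{document}
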